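\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theoremBK}{Theorem BK}
\newtheorem*{theoremM}{Theorem M}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\SL{\mathrm{SL}}
\def\fM{\mathfrak{M}}
\def\fN{\mathfrak{N}}
\def\fm{\mathfrak{m}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vh}{\mathbf{h}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}

\title{On Zaremba's conjecture for simultaneous approximation}
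\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of Zaremba's conjecture for simultaneous approximation
in every dimension $d\ge2$. Namely, there is $c=c(d)>0$ such that every
integer $q\ge2$ is the denominator of a point $\va/q\in\R^d$ with
$\|m\va/q\|\ge cm^{-1/d}$ for all integers $0<m<q$.
\end{abstract}

\section{Introduction}

Let $\xi\in\R^d$. We write $|\xi|$ for its maximum norm and $\|\xi\|$ for its
distance to $\Z^d$ in that norm. The point $\xi$ is \emph{badly approximable}
if $m^{1/d}\|m\xi\|$ is bounded away from zero as $m$ runs through the
positive integers. A rational point can imitate this behaviour only until $m$
reaches its denominator. Accordingly, for $q\ge2$ and $\va\in\Z^d$, we call the
fraction $\va/q$ \emph{$c$-badly approximable} if
\begin{equation}\label{def_bad}
\left\|\frac{m\va}{q}\right\|\ge \frac{c}{m^{1/d}}\qquad\text{for all integers }0<m<q.
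\end{equation}
The question is which denominators $q$ occur when $c$ is fixed.

\begin{remark}
Condition~\eqref{def_bad} forces $q$ to be the exact denominator of $\va/q$.
By Dirichlet's theorem, no exponent smaller than $1/d$ is possible
in~\eqref{def_bad} for fixed $c$ and large $q$.
\end{remark}

For $d=1$, condition~\eqref{def_bad} amounts to a bound on the partial
quotients of $a/q$. Zaremba~\cite{Za} conjectured in 1972 that a single bound
serves all $q$. Niederreiter~\cite{Ni} confirmed this for the powers of $2$
and $3$. In 2014, Bourgain and Kontorovich~\cite{BK} applied the circle method
to products of matrices and obtained

\begin{theoremBK}
The denominators of the reduced fractions whose partial quotients do not
exceed $50$ form a set of density one.
\end{theoremBK}

Their method was refined by Frolenkov and Kan~\cite{FK}, and Huang~\cite{Hu}
replaced $50$ by $5$. For individual prime denominators, Moshchevitin, Murphy
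and Shkredov~\cite{MMS} obtained partial quotients of size
$O(\log q/\log\log q)$, and a recent preprint of Shkredov~\cite{Sh} announces
an absolute bound. We neither use nor add to the results for $d=1$.

Much less is known for $d\ge2$. Badly approximable real points form a set of
full Hausdorff dimension~\cite{Sc69}, but this gives no control over a
prescribed denominator. For prime $q$, counting the vectors $\va$ which
violate~\eqref{def_bad} for each $m$ shows that one can take $c$ of order
$(\log q)^{-1/d}$. We are not aware of an earlier result, in any dimension
$d\ge2$, that gives a constant $c$ valid for all $q$, or even for all primes.
Theorem~\ref{th_main} below provides one. The multiplicative version of the
problem, which is related to Littlewood's conjecture, is a different question
and is not treated here.

\subsection{Rational points and lattices}

Put $n=d+1$. For a lattice $\Lambda$, let $\lambda(\Lambda)$ be the least norm
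of its non-zero vectors. We use Mahler's compactness criterion in the
following form~\cite[Chapter V]{Ca}.

\begin{theoremM}
For every $c>0$ there is a compact set $\Omega\subset\SL_n(\R)$ such that each
unimodular lattice $\Lambda\subset\R^n$ with $\lambda(\Lambda)\ge c$ equals
$H\Z^n$ for some $H\in\Omega$.
\end{theoremM}

As in Dani's correspondence~\cite{Da}, attach to $\va/q$ the unimodular
lattices
\begin{equation}\label{def_LT}
\Lambda_T=\left\{\left(m/T,\;T^{1/d}(m\va/q-\mathbf p)\right):\ m\in\Z,\ \mathbf p\in\Z^d\right\}.
\end{equation}
They leave every compact set as $T\to\infty$. On the other hand,
\eqref{def_bad} gives $\lambda(\Lambda_T)\ge\min(c,1)$ for $1\le T\le q$. So we
are looking for a trajectory which stays in a fixed compact set and then
diverges at a time that is prescribed exactly. Our main result says that one
always exists.

\begin{theorem}\label{th_main}
For every $d\ge2$ there is $c=c(d)>0$ such that for every integer $q\ge2$
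there is $\va\in\Z^d$ for which $\va/q$ is $c$-badly approximable.
\end{theorem}

\begin{corollary}\label{cor_main}
Let $d\ge2$. For every $q\ge2$ there is a point $\xi$ of order $q$ in
$\R^d/\Z^d$ such that, for each $M\le q$, the points $0,\xi,\dots,(M-1)\xi$ are
$cM^{-1/d}$-separated and $CM^{-1/d}$-dense. Here $c,C>0$ depend only on $d$.
\end{corollary}

We construct a large family of badly approximable integer vectors $\vy$ as
products of matrices, and solve $\vx\cdot\vy=q$, with $\vx$ bounded, by the
circle method. The use of products that can be cut at every scale, and the
treatment of the resulting bilinear sums by Cauchy--Schwarz and Poisson
summation, come from~\cite{BK}. Lemma~\ref{lem_tree} is a standard application
of the simplex lemma of Davenport and Schmidt, see~\cite{KTV}.

Two difficulties are specific to our setting. First, for $d\ge2$ a long
concatenation of bounded trajectories need not be bounded, and
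Subsection~\ref{ss_words} deals with this. Second, for $d=2$ the second moment
estimates taken with absolute values just fail. They are supplemented in
Subsection~\ref{ss_sums} by a large sieve argument and by Weil's bound.

\section{Preliminary constructions and estimates}

Fix $d\ge2$, a number $0<\varepsilon\le10^{-4}$, and the least integer
$B\ge10d$ with $B^{d\varepsilon}\ge4$. Unless stated otherwise, implied
constants depend only on $d$ and $\varepsilon$. A matrix is \emph{bounded} if
it lies in a compact subset of $\SL_n(\R)$ depending only on these data.

The coordinates of $\R^n$ are numbered from $0$ to $d$, the standard basis is
$\ve_0,\dots,\ve_d$, and we write $\vw=(w_0,\bar w)$ with $\bar w\in\R^d$. Put
$e(t)=e^{2\pi it}$ and
$$
g=\begin{pmatrix}B^d&0\\0&B^{-1}I_d\end{pmatrix},\qquad
u(\xi)=\begin{pmatrix}1&0\\ \xi&I_d\end{pmatrix}.
$$
Then $gu(\xi)g^{-1}=u(B^{-n}\xi)$. Let $\mathcal P\subset\SL_n(\R)$ be the
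stabiliser of the line $\R\ve_0$. For $P\in\mathcal P$ and $t\ge0$ we have
\begin{equation}\label{eq_P}
|g^{-t}Pg^t-I|\le|P-I|,
\end{equation}
where $|\cdot|$ is the maximum norm of the entries.

\subsection{Blocks, words and badly approximable vectors}\label{ss_words}

\begin{lemma}\label{lem_tree}
Put $c_0=1/(2nB^d)$. Let $\Lambda$ be a unimodular lattice with
$\lambda(\Lambda)\ge c_0$, and let $s\ge1$ be an integer. There are at least
$2^{-s}B^{nds}$ points $\xi\in B^{-ns}\Z^d\cap[0,1)^d$ such that
$$
\lambda(g^{-s}u(-\xi)\Lambda)\ge c_0,\qquad
\lambda(g^{-t}u(-\xi)\Lambda)\ge c_0/2\quad(t=0,\dots,s).
$$
\end{lemma}

\begin{proof}
Suppose that $\xi\in[0,1)^d$ and $\lambda(g^{-1}u(-\xi)\Lambda)<c_0$. Then some
non-zero $\vw\in\Lambda$ satisfies $|w_0|<c_0B^d$ and
$|\bar w-w_0\xi|<c_0/B$. Since $|\vw|\ge c_0$, we have $|w_0|\ge c_0/2$, and so
$|\xi-\bar w/w_0|<2/B$.

All vectors $\vw$ arising in this way have norm less than $1/n$. Any $n$ of
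them have an integer determinant of modulus less than one, so they all lie in
one linear hyperplane. Hence the points $\xi$ under consideration lie within
$2/B$ of one affine hyperplane. They make up a proportion at most
$4d/B+B^{-n}\le1/2$ of the grid $B^{-n}\Z^d\cap[0,1)^d$.

Apply this $s$ times, starting from $\Lambda^{(0)}=\Lambda$, to choose grid
points $\xi^{(t)}$ for which
$\Lambda^{(t)}=g^{-1}u(-\xi^{(t)})\Lambda^{(t-1)}$ satisfies
$\lambda(\Lambda^{(t)})\ge c_0$. Put $\xi=\sum_tB^{-n(t-1)}\xi^{(t)}$. Then
$g^{-t}u(-\xi)\Lambda=u(-\xi')\Lambda^{(t)}$, where $|\xi'|\le1$, and $\xi'=0$
for $t=s$.
\end{proof}

Let $s_*$ be a large constant, depending only on $d$ and $\varepsilon$. Every
integer $N\ge s_*$ is the sum of a sequence of the form
$$
(s_1,\dots,s_k)=(s_*,\,s_*+1,\,\dots,\,s-1,\;s',\;s-1,\,\dots,\,s_*),\qquad s\le s'\le3s.
$$
Put $S_j=s_1+\dots+s_j$ and $S_0=0$. Then $\sum_js_j^{-2}\le4/s_*$ and
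\begin{equation}\label{eq_mesh}
s_j\ll1+\min(S_{j-1},N-S_j)^{1/2}.
\end{equation}

Let $\Omega\ni I$ be given by Theorem~M for $c=c_0$. Starting from $H_0=I$, we
construct matrices $H_j\in\Omega$ with $\lambda(H_j\Z^n)\ge c_0$. Apply
Lemma~\ref{lem_tree} to $H_{j-1}\Z^n$ and $s_j$. For each resulting point $\xi$
choose $\gamma(\xi)\in\SL_n(\Z)$ such that
$$
H(\xi):=g^{-s_j}u(-\xi)H_{j-1}\gamma(\xi)\in\Omega.
$$
Divide $\Omega$ into $O(s_j^{2n^2})$ parts, in each of which any two matrices
satisfy $|H'H^{-1}-I|\le s_j^{-2}$. Classify the points $\xi$ by the part
containing $H(\xi)$ and by the residue of $B^{ns_j}\xi$ modulo $10$. Let
$\Xi_j$ be a largest class, and let $H_j$ be one of the matrices $H(\xi)$ with
$\xi\in\Xi_j$. If $s_*$ is large enough, then
\begin{equation}\label{eq_card}
\#\Xi_j\ge4^{-s_j}B^{nds_j}.
\end{equation}

Since $H_k$ is bounded, we can fix a primitive vector $\vy_k\in\Z^n$ with
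$H_k\vy_k=\sigma_k(1,\zeta_k)$, where $1\ll\sigma_k\ll1$ and $|\zeta_k|\le1$.
A \emph{word} is an element $(\xi_1,\dots,\xi_k)$ of
$\Xi_1\times\dots\times\Xi_k$, and its entries are called \emph{blocks}. Given
a word, let $\gamma_j$ be the matrix attached to $\xi_j$ above and put
$$
\vy_i=\gamma_{i+1}\cdots\gamma_k\vy_k,\qquad Y_i=B^{d(N-S_i)}\qquad(0\le i\le k).
$$
The column vectors $\vy_i$ are primitive.

\begin{lemma}\label{lem_words}
For each word there are $\zeta_0,\dots,\zeta_k\in[-2,2]^d$, with $\zeta_i$
depending only on $\xi_{i+1},\dots,\xi_k$, which have the following
properties.
\begin{enumerate}
\item[(a)] We have $\vy_i=\sigma_iY_iH_i^{-1}(1,\zeta_i)$ with
$1\ll\sigma_i\ll1$, and $\gamma_1\cdots\gamma_i=u(\zeta_0)g^{S_i}M_i$ with
$M_i$ bounded.
\item[(b)] If two words differ in one of the blocks $i+1,\dots,l$, then their
points $\zeta_i$ are at least $B^{-n(S_l-S_i)}$ apart.
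\item[(c)] Every $\vw\in\Z^n\setminus\R\vy_0$ satisfies
$|\vw\wedge\vy_0|\gg Y_0|\vw|^{-1/d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By construction, $H_{j-1}\gamma_j=u(\xi_j)g^{s_j}E_jH_j$ with
$|E_j-I|\le s_j^{-2}$. For $j=k,\dots,1$ define $\zeta_j^*$,
$P_j\in\mathcal P$ and $\zeta_{j-1}$ by
$$
E_ju(\zeta_j)=u(\zeta_j^*)P_j,\qquad \zeta_{j-1}=\xi_j+B^{-ns_j}\zeta_j^*.
$$
The map $\zeta_j\mapsto\zeta_j^*$ is the projective action of $E_j$. On
$[-2,2]^d$ it is $O_d(s_j^{-2})$-close to the identity in the $C^1$ norm.
Hence $|\zeta_j^*|\le3$, $|\zeta_{j-1}|\le2$ and $|P_j-I|\ll_d s_j^{-2}$.

The bounded matrices $F_j=u(-\zeta_j)H_j$ satisfy
$F_{j-1}\gamma_j=g^{s_j}P_jF_j$. Therefore
\begin{equation}\label{eq_prod}
\gamma_{i+1}\cdots\gamma_l=F_i^{-1}g^{S_l-S_i}P_{i,l}F_l,
\end{equation}
where $P_{i,l}\in\mathcal P$ is a product of conjugates $g^{-t}P_jg^t$ with
$t\ge0$. By~\eqref{eq_P} and the bound on $\sum s_j^{-2}$, we have
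$|P_{i,l}-I|\le1/2$ when $s_*$ is large. As $F_k\vy_k=\sigma_k\ve_0$, this
gives (a).

For (b), let $j$ be the first index after $i$ at which the words differ. Their
blocks $\xi_j$ are at least $10B^{-ns_j}$ apart, so their points $\zeta_{j-1}$
are at least $4B^{-ns_j}$ apart. Each common block $j'$ between $i$ and $j$
multiplies this distance by $B^{-ns_{j'}}(1+O_d(s_{j'}^{-2}))$. The product of
the factors in brackets is at least $1/2$.

For (c), let $0\le t\le s_j$. By~\eqref{eq_prod},
$$
g^{-S_{j-1}-t}F_0\Z^n=(g^{-t}P_{0,j-1}g^t)\;u\bigl(-B^{n(t-s_j)}\zeta_j^*\bigr)\;g^{-t}u(-\xi_j)H_{j-1}\Z^n.
$$
The first two factors are bounded. So Lemma~\ref{lem_tree} gives a constant
$0<c_1<1$ such that $\lambda(g^{-t}F_0\Z^n)\ge c_1$ for $t=0,\dots,N$.

Now let $t$ be the least integer with $B^{-dt}|\vw|<c_1$, so that $t\ge1$ and
$B^t\ll|\vw|^{1/d}$. If $t\le N$, then $B^t|\bar w-w_0\zeta_0|\ge c_1$. If
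$t>N$, note that $g^{-N}F_0\vy_0=\sigma_0\ve_0$ and $g^{-N}F_0\vw$ are
independent vectors of a lattice with $\lambda\ge c_1$. They span an area
$\gg1$, so $B^N|\bar w-w_0\zeta_0|\gg1$. In both cases
$|\bar w-w_0\zeta_0|\gg|\vw|^{-1/d}$, and (c) follows.
\end{proof}

Take a constant $C_0$ such that always $C_0^{-1}\le\sigma_0\le C_0$. Fix a
smooth function $W\ge0$ on $\R^n$ with integral one, which is positive
precisely on the open box
$$
(4C_0)^{-1}<t_0<4C_0,\qquad|\bar t\,|<(16dC_0)^{-1}.
$$
On this box $t_0+\bar t\cdot\zeta_0\ge(8C_0)^{-1}$.

Let $L_0$ be a large parameter, and let $q$ be large in terms of $L_0$. Choose
$N$ so that $L:=q/B^{dN}$ lies in $[L_0,B^dL_0)$. The implied constants in this
section do not depend on $L_0$, and $o(1)$ refers to $q\to\infty$ with $L_0$
fixed.

Choose a word uniformly at random. Independently, choose a primitive row
vector $\vx_0\in\Z^n$ with probability proportional to $W(\vx_0/L)$. Put
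$$
\vx_i=\vx_0\gamma_1\cdots\gamma_i,\qquad X_i=LB^{dS_i}.
$$
For every $i$ the primitive vectors $\vx_i$ and $\vy_i$ are independent, and
$$
\vx_i\cdot\vy_i=\vx_0\cdot\vy_0,\qquad|\vx_i|\ll X_i,\qquad|\vy_i|\asymp Y_i,\qquad X_iY_i=q.
$$

\begin{lemma}\label{lem_prob}
For all $\vx,\vy\in\Z^n$,
\begin{equation}\label{eq_atoms}
\PP(\vx_i=\vx)\ll4^{S_i}X_i^{-n},\qquad\PP(\vy_i=\vy)\le4^{N-S_i}Y_i^{-n}.
\end{equation}
Moreover, let $i\le l\le l'$, $1\le K\le B^{n(S_l-S_i)}$ and $1\le r\le Y_{l'}$.
The probability that $\zeta_i$ lies in a given ball of radius $O(1/K)$ and
$\vy_i$ lies in a given class modulo $r$ is
\begin{equation}\label{eq_joint}
\ll4^{S_l-S_i+N-S_{l'}}K^{-d}r^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_words}(a,b), the direction of $\vy_i$ determines the blocks
$i+1,\dots,k$. Together with~\eqref{eq_card}, this gives the second bound
in~\eqref{eq_atoms}. It also shows that $\Gamma=\gamma_1\cdots\gamma_i$
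determines the first $i$ blocks.

For the first bound it is now enough to show that $\vx_0\Gamma=\vx$ holds for
only $O(1)$ pairs $(\vx_0,\Gamma)$. Complete the blocks of $\Gamma$ to a word
in any way. By the choice of $W$, the vector $\vx_0u(\zeta_0)$ is proportional
to the top row of a bounded matrix $P\in\mathcal P$. Thus
$$
\Gamma=u(\zeta_0)P^{-1}g^{S_i}M,\qquad M=(g^{-S_i}Pg^{S_i})M_i,
$$
where $M$ is bounded and its top row is proportional to $\vx$. For a second
pair $(\vx_0',\Gamma')$, the top row of $M'M^{-1}$ is proportional to $\ve_0$,
so $g^{S_i}M'M^{-1}g^{-S_i}$ is bounded. Then $\Gamma'\Gamma^{-1}$ is a bounded
integer matrix, as required.

Finally, by Lemma~\ref{lem_words}(b), the condition on $\zeta_i$ leaves
$O((B^{n(S_l-S_i)}/K)^d)$ choices for the blocks $i+1,\dots,l$. Once all blocks
up to $l'$ are fixed, the congruence prescribes $\vy_{l'}$ modulo $r$. This
leaves $O((Y_{l'}/r)^n)$ choices for the remaining blocks.
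Now~\eqref{eq_joint} follows from~\eqref{eq_card}.
\end{proof}

\subsection{Using the product structure to estimate exponential sums}\label{ss_sums}

Besides the divisor bound, we need three classical facts.
\begin{itemize}
\item \emph{The large sieve}~\cite{Hx}. If the points $\omega\in\R^n/\Z^n$ are
$1/Z$-separated and $\beta$ is supported on integer vectors of norm $O(Z)$,
then
$\sum_\omega|\sum_\vz\beta_\vz e(\omega\cdot\vz)|^2\ll Z^n\sum_\vz|\beta_\vz|^2$.
\item \emph{Schmidt's estimate}~\cite{Sc68}. There are $O(\Delta^n)$ primitive
sublattices of $\Z^n$ of rank two and covolume at most $\Delta$.
\item \emph{Weil's bound}~\cite{We,Bo}. If a rational function $f$ over
$\mathbb F_p$ has bounded degree and a simple pole, then the sum of $e(f(t)/p)$
over the points $t\in\mathbb F_p$ other than the poles is $O(\sqrt p)$.
\end{itemize}
We write $c_r(m)=\sum_{a\bmod r,\,(a,r)=1}e(am/r)$ for the Ramanujan sum, so
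that $|c_r(m)|\le(r,m)$.

For a measurable set $\fN\subset\R/\Z$ put
$$
I(\fN)=\int_\fN\E\,e\bigl(\theta(\vx_0\cdot\vy_0-q)\bigr)\,d\theta.
$$
Then $I(\R/\Z)=\PP(\vx_0\cdot\vy_0=q)$.

Fix a Schwartz function $\phi\ge0$ with $\hat\phi$ supported in $[-1,1]$, and
put $\Phi(\vx)=\prod_j\phi(x_j)$. We choose $\phi$ so that always
$\Phi(\vx_i/X_i)\ge1$.

\begin{lemma}\label{lem_CS}
Let $X=X_i$, and let $\vy,\vy'$ be independent copies of $\vy_i$. Then
$|I(\fN)|^2\ll4^{S_i}\,\E\,V(\vy,\vy')$, where
$$
V(\vy,\vy')=\sum_{\vh\in\Z^n}\iint_{\fN^2}\hat\Phi\bigl(X(\vh-\theta\vy+\theta'\vy')\bigr)\,e(-q(\theta-\theta'))\,d\theta\,d\theta'.
$$
Moreover, $|V(\vy,\vy')|$ is at most a constant times the measure of the set of
$(\theta,\theta')\in\fN^2$ with $\|\theta\vy-\theta'\vy'\|\le1/X$.
\end{lemma}

\begin{proof}
Put $G(\vx)=\E_\vy\int_\fN e(\theta(\vx\cdot\vy-q))\,d\theta$. By
Cauchy--Schwarz and~\eqref{eq_atoms},
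$$
|I(\fN)|^2\le\E|G(\vx_i)|^2\ll4^{S_i}X^{-n}\sum_{\vx\in\Z^n}\Phi(\vx/X)|G(\vx)|^2.
$$
Expand the square and apply Poisson summation in $\vx$. The last assertion
follows from the support of $\hat\Phi$.
\end{proof}

Let $Q_1$ be the largest power of two not exceeding $q^{1/20}$. For $Q\le Q_1$
let $\fM(Q)$ be the union of the disjoint arcs
$$
\{a/r+\kappa/q:\ |\kappa|\le Q\},\qquad r\le Q,\quad(a,r)=1.
$$
For powers of two $1\le R,K\le Q_1$, let $\fN(R,K)$ be the part of $\fM(Q_1)$
on which $R/2<r\le R$ and $K/2<\max(1,|\kappa|)\le K$.

\begin{proposition}\label{prop_mid}
If $Q=\max(R,K)$ exceeds a suitable constant, then
$I(\fN(R,K))\ll q^{-1}Q^{-1/40}$.
\end{proposition}

\begin{proof}
Write $\fN=\fN(R,K)$. Choose $i$ minimal, then $l$ minimal, and $l'$ maximal,
subject to
$$
B^{dS_i}\ge Q^{11},\qquad B^{d(S_l-S_i)}\ge Q,\qquad Y_{l'}\ge Q^2.
$$
By~\eqref{eq_mesh}, $B^{d(S_l+N-S_{l'})}\ll Q^{15}\le q^{3/4}$. So these indices
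exist, $l\le l'$, and
\begin{equation}\label{eq_loss}
4^{S_l+N-S_{l'}}\ll Q^{15\varepsilon}.
\end{equation}
Put $X=X_i$ and $Y=Y_i$. We prove two estimates.

\smallskip\noindent\emph{A saving in $K$.}
Let $\theta=a/r+\kappa/q$ and $\theta'=a'/r'+\kappa'/q$ lie in $\fN$, and
suppose that $\|\theta\vy-\theta'\vy'\|\le1/X$. The vectors $\kappa\vy/q$ and
$\kappa'\vy'/q$ are $O(Q^{-10})$, while $rr'\le Q^2$. Hence
$a\vy/r\equiv a'\vy'/r'$ modulo $\Z^n$. As $\vy$ and $\vy'$ are primitive, we
get
$$
r'=r,\qquad a'\vy'\equiv a\vy\pmod r,\qquad\kappa\vy-\kappa'\vy'=O(Y).
$$
The last relation gives $|\vy\wedge\vy'|\ll Y^2/K$, so the corresponding
points $\zeta_i$ are $O(1/K)$ apart.

Fix $\theta$ and $\vy$. There are at most $r$ values of $a'$. For each of them
the probability of a suitable $\vy'$ is bounded by~\eqref{eq_joint}. For each
such $\vy'$, the number $\kappa'$ is confined to an interval of length $O(1)$.
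The measure of $\fN$ is $O(R^2K/q)$, so Lemma~\ref{lem_CS}
and~\eqref{eq_loss} yield
\begin{equation}\label{eq_A}
|I(\fN)|^2\ll Q^{15\varepsilon}\cdot\frac{R^2K}{q}\cdot\frac{R^{1-n}K^{-d}}{q}\le\frac{Q^{15\varepsilon}}{q^2K}.
\end{equation}

\smallskip\noindent\emph{A saving in $R$.}
Fix $\kappa$ and the blocks $i+1,\dots,l'$. Put
$M=\gamma_{i+1}\cdots\gamma_{l'}$, $\vx=\vx_i$ and $\vz=\vy_{l'}$. Summing the
integrand of $I(\fN)$ over $a$ and $r$ gives
\begin{equation}\label{eq_sumr}
\E\;e\bigl(\kappa(\vx M\vz-q)/q\bigr)\sum_{R/2<r\le R}c_r(\vx M\vz-q).
\end{equation}
Cover the range of $\vx$ by disjoint cubes of side
$\lceil X/Q^4\rceil\ge Q^7$. In the exponential factor, replace $\vx$ by a
corner of its cube. This changes~\eqref{eq_sumr} by $O(1/Q)$. For primitive
$\vx$ in a fixed cube, the average over $\vz$ then equals $\sum_rG_r(\vx)$,
where
$$
G_r(\vx)=\mathbf 1_{\gcd(\vx,r)=1}\sum_\vz\beta_\vz\,c_r(\vx M\vz-q),\qquad|\beta_\vz|=\PP(\vy_{l'}=\vz).
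$$
We regard $G_r$ as an $r$-periodic function on $\Z^n$, and use the norm and
inner product given by the mean over a period.

Put $\hat\beta(\omega)=\sum_\vz\beta_\vz e(\omega\cdot\vz)$. For each $a$
coprime to $r$, the map $\vx\mapsto a\vx M$ permutes the primitive classes
modulo $r$. Therefore
$$
\|G_r\|_2^2\le r^{2-n}\sum_{\vb\bmod r,\ \gcd(\vb,r)=1}|\hat\beta(\vb/r)|^2.
$$
The points $\vb/r$ are $Q^{-2}$-separated. Since $n\ge3$, the large sieve
and~\eqref{eq_atoms} give $\sum_r\|G_r\|_2^2\ll4^{N-S_{l'}}R^{-1}$.

We now bound $\sum_{r,r'}|\langle G_r,G_{r'}\rangle|$ according to the size of
$r_0=(r,r')$. Let $\tau$ be the divisor function. For a given $r$, there are at
most $\tau(r)R^{3/4}$ values of $r'$ with $r_0>R^{1/4}$. So these pairs
contribute $O(4^{N-S_{l'}}R^{-2/9})$.

For the other pairs we use that $\langle G_r,G_{r'}\rangle$ is unchanged if
both functions are averaged over the classes modulo $r_0$. Detect the
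condition $\gcd(\vx,r)=1$ by M\"obius inversion over $f\mid r$. Because $M\vz$
is primitive, the sum of $e(a\vx M\vz/r)$ over the multiples of $f$ in a class
modulo $r_0$ vanishes unless $\operatorname{lcm}(f,r_0)=r$. Hence the average
of $G_r$ over such a class is at most $r\tau(r)(r_0/r)^n\ll\tau(r)R^{-5/4}$ in
modulus. These pairs therefore contribute $O(R^{-2/9})$.

Since $|G_r|\le r$, the mean of $|\sum_rG_r|^2$ over our cube differs from its
mean over a period by $O(R^6/Q^7)$. By Cauchy--Schwarz, \eqref{eq_atoms}
and~\eqref{eq_loss}, the expression~\eqref{eq_sumr} is
$O(Q^{8\varepsilon}R^{-1/9})$. Averaging over the fixed blocks and integrating
over $\kappa$, we obtain
\begin{equation}\label{eq_B}
I(\fN)\ll q^{-1}Q^{8\varepsilon}KR^{-1/9}.
\end{equation}

Take the geometric mean of the bounds for $|I(\fN)|$ given by~\eqref{eq_A}
and~\eqref{eq_B}, with weights $3/4$ and $1/4$. It is at most a constant times
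$q^{-1}Q^{8\varepsilon}K^{-1/8}R^{-1/36}\le q^{-1}Q^{-1/40}$.
\end{proof}

The next lemma is needed only for $d=2$.

\begin{lemma}\label{lem_weil}
Let the lattice $\Lambda\subset\Z^2$ be generated by two independent vectors of
norm $O(Y)$, and let $D_2$ be an odd squarefree divisor of its index. For each
prime $p\mid D_2$ let $b_p\in\mathbb F_p^*$, and let $\ell_p$ be a linear form
modulo $p$ which vanishes on $\Lambda$ and has both coefficients non-zero. Put
$$
\Psi(v,v')=\prod_{p\mid D_2}e\bigl(b_p\,\ell_p(v,v')^{-1}/p\bigr),
$$
where the inverse is taken modulo $p$, and a factor is zero if
$\ell_p(v,v')=0$. Then, for any $|\alpha_v|,|\alpha'_{v'}|\le1$,
$$
\sum_{|v|,|v'|\ll Y}\alpha_v\alpha'_{v'}\Psi(v,v')\ll Y^{2+o(1)}D_2^{-1/8}\qquad(Y\to\infty).
$$
\end{lemma}

\begin{proof}
By two applications of Cauchy--Schwarz, the fourth power of the modulus of the
sum is
$$
\ll Y^4\sum_{|\delta|,|\delta'|\ll Y}\Bigl|\sum_{v,v'}\Psi(v,v')\,\overline{\Psi(v+\delta,v')}\,\overline{\Psi(v,v'+\delta')}\,\Psi(v+\delta,v'+\delta')\Bigr|,
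$$
where $(v,v')$ runs over a rectangle with sides $O(Y)$. As a function of
$t=\ell_p(v,v')$, the factor at $p$ of the inner summand has the phase
$$
b_p\Bigl(\frac1t-\frac1{t+A}-\frac1{t+A'}+\frac1{t+A+A'}\Bigr),\qquad A=\ell_p(\delta,0),\quad A'=\ell_p(0,\delta').
$$
If $p\nmid\delta\delta'$, then $AA'\ne0$ and the phase has a simple pole at
$t=0$, because $p$ is odd. By Weil's bound, the normalised Fourier coefficients
of this factor are then $O(p^{-1/2})$.

So the inner summand is a linear combination of the characters
$e(\omega\cdot(v,v'))$, $\omega\in\Lambda^*/\Z^2$, with coefficients
$\ll Y^{o(1)}(\delta\delta',D_2)^{1/2}D_2^{-1/2}$. Here $\Lambda^*$ is the dual
lattice. Its non-zero vectors have norm $\gg1/Y$, and hence
$$
\sum_{\omega\in\Lambda^*/\Z^2}\min(Y,\|\omega_1\|^{-1})\min(Y,\|\omega_2\|^{-1})\ll Y^{2+o(1)}.
$$
Since $D_2\ll Y^2$, we also have
$\sum_{\delta,\delta'}(\delta\delta',D_2)^{1/2}\ll Y^{2+o(1)}$. The fourth power
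is therefore $\ll Y^{8+o(1)}D_2^{-1/2}$.
\end{proof}

\begin{proposition}\label{prop_minor}
Let $\fm$ be the complement of $\fM(Q_1)$. Then $I(\fm)=o(1/q)$.
\end{proposition}

\begin{proof}
Put $\eta=1/2000$. By~\eqref{eq_mesh}, we can choose $i$ so that $Y=Y_i$
satisfies
$$
Y=q^{3/10+o(1)}\quad\text{if }n\ge4,\qquad Y=q^{1/3+\eta+o(1)}\quad\text{if }n=3.
$$
Put $X=q/Y$ and apply Lemma~\ref{lem_CS} with $\fN=\fm$. We have
$4^N\le q^\varepsilon$ and $3\varepsilon<\eta$. So by~\eqref{eq_atoms} it
suffices to prove
\begin{equation}\label{eq_goal}
Y^{-2n}\sum_{\vy,\vy'}\beta_\vy\beta_{\vy'}V(\vy,\vy')\ll q^{-2-\eta+o(1)}
\end{equation}
for weights $0\le\beta_\vy\le1$ supported on the values of $\vy_i$. These
values are primitive, pairwise non-parallel, and of norm $\asymp Y$.

\smallskip\noindent\emph{Step 1: the diagonal and the unfolding.}
If $\vy=\vy'$, a contributing vector $\vh$ has $|\vh\wedge\vy|\ll Y/X=o(1)$.
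Thus $\vh\in\Z\vy$ and $\|\theta-\theta'\|\ll1/q$. The diagonal therefore
contributes $O(Y^{-n}/q)$ to~\eqref{eq_goal}, which is acceptable.

Let $\vy\ne\vy'$. Put $\Pi=\Z^n\cap(\R\vy+\R\vy')$ and
$$
\iota=[\Pi:\Z\vy+\Z\vy'],\qquad K=Y^2/|\vy\wedge\vy'|\gg1.
$$
In $V(\vy,\vy')$ we may let $\vh$ run over the group
$\mathcal H=\Z^n/(\Z\vy+\Z\vy')$, and $\theta,\theta'$ over the preimage of
$\fm$ in $\R$. Each class $\vh$ contributes
\begin{equation}\label{eq_class}
\ll\frac1{X^2|\vy\wedge\vy'|}=\frac K{q^2}.
\end{equation}
The torsion subgroup of $\mathcal H$ is the image of $\Pi$. It is cyclic of
order $\iota$, since $\vy$ is primitive. Call a class \emph{small} if its order
is at most $Q_1$. We make two observations.

(i) \emph{A small class contributes nothing unless $K\gg Q_1$.} Indeed, write
$\vh=\theta_0\vy-\theta_0'\vy'$. The denominator of $\theta_0$ is at most
$Q_1$, and on the support of the integrand $|\theta-\theta_0|\ll K/q$.

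(ii) \emph{For all other classes the restriction $\theta,\theta'\in\fm$ can be
dropped.} Indeed, suppose that $\theta=a/r+\kappa/q$, with $r,|\kappa|\le Q_1$,
at a point of the support. Then
$|(r\vh-a\vy)\wedge\vy'|\ll Q_1^2Y/X=o(1)$. So $r\vh-a\vy\in\Z\vy'$, and the
class is small. The same argument applies to $\theta'$.

\smallskip\noindent\emph{Step 2: the case $n\ge4$.}
A contributing class has $|\vh\wedge\vy\wedge\vy'|\ll Y^2/X=o(1)$, so it is a
torsion class. Let $\Delta\asymp Y^2/(\iota K)$ be the covolume of $\Pi$.
By~\eqref{eq_class}, $V(\vy,\vy')\ll1/(X^2\Delta)$. By (i), it vanishes unless
$\iota>Q_1$ or $K\gg Q_1$, and in both cases $\Delta\ll Y^2/Q_1$.

The lattice $\Pi$ contains two independent vectors of norm $O(Y)$, so it
contains $O(Y^2/\Delta)$ vectors of norm $O(Y)$. By Schmidt's estimate, the
off-diagonal part of~\eqref{eq_goal} is
$$
\ll Y^{-2n}\sum_{\Pi:\ \Delta\ll Y^2/Q_1}\frac{Y^4}{X^2\Delta^3}\ll\frac{Y^{4-2n}}{X^2}\Bigl(\frac{Y^2}{Q_1}\Bigr)^{n-3}\le\frac1{q^2Q_1}.
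$$
This settles the case $n\ge4$. From now on $n=3$.

\smallskip\noindent\emph{Step 3: the torsion classes for $n=3$.}
Write $\vy-\vy'=t\vv$ and $\vy\times\vy'=\iota\vn$, where $t\ge1$ and
$\vv,\vn$ are primitive. Then $t\mid\iota$ and $\vv\cdot\vn=0$.

For $U,U'\ge1$, there are $O((UU')^2q^{o(1)})$ orthogonal pairs of non-zero
vectors with $|\vv|\le U$ and $|\vn|\le U'$, provided that $U,U'\le q$. To see
this when some product $v_jn_j$ is non-zero, fix the other four coordinates
and use the divisor bound. Otherwise the two vectors have disjoint supports,
and the bound is clear.

Given $t,\iota,\vv,\vn$, the vector $\vy$ is determined modulo $\Z\vv$, which
leaves $O(Y/|\vv|)$ choices. Also $|\vv|\ll Y/t$ and $|\vn|=Y^2/(\iota K)$.
Summing over dyadic ranges of $|\vv|$, we find that the number of pairs
$(\vy,\vy')$ with given $t,\iota$ and with $K$ in a given dyadic range is
\begin{equation}\label{eq_pairs}
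\ll q^{o(1)}\,\frac{Y^6}{K^2\iota^2t}.
\end{equation}

If $K\gg Q_1$, bound each of the $\iota$ torsion classes by~\eqref{eq_class}.
By~\eqref{eq_pairs}, their total contribution to~\eqref{eq_goal} is
$\ll q^{-2+o(1)}Q_1^{-1}$.

Otherwise, (i) and (ii) show that the torsion classes contribute a common
factor $O(K/q^2)$ times the sum of the character
$$
\psi(\theta_0\vy-\theta_0'\vy')=e(-q(\theta_0-\theta_0'))
$$
over the torsion classes of order greater than $Q_1$. The homomorphism
$\theta_0\vy-\theta_0'\vy'\mapsto\theta_0-\theta_0'\bmod1$ has kernel
$\Z\vv/t\Z\vv$, so $\#\ker\psi\le t\,(q,\iota)$. For each $r\mid\iota$, the sum
of $\psi$ over the classes of order $r$ is a Ramanujan sum, of modulus at most
$\#\ker\psi$. By~\eqref{eq_pairs}, the contribution to~\eqref{eq_goal} is
$$
\ll q^{-2+o(1)}\sum_{\iota>Q_1}\frac{(q,\iota)}{\iota^2}\ll q^{-2+o(1)}Q_1^{-1}.
$$

\smallskip\noindent\emph{Step 4: the remaining classes for $n=3$.}
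These are the classes with $\nu:=\det(\vy,\vy',\vh)\ne0$. They contribute only
if $|\nu|\ll|\vy\wedge\vy'|/X\ll q^{3\eta+o(1)}$. The number $\nu$ is a multiple
of $\iota$, and each multiple occurs for exactly $\iota$ classes.
By~\eqref{eq_class}, all these classes together contribute to $V(\vy,\vy')$ at
most
\begin{equation}\label{eq_triv}
O(X^{-3})=O(q^{-2+3\eta+o(1)}).
\end{equation}

We gain on this bound by summing over the last coordinates. Write
$\vy=(y_0,y_1,v)$ and $\vy'=(y_0',y_1',v')$, and put $D=y_0y_1'-y_1y_0'$ and
$T=q^{4\eta}$. Call $(y_0,y_1,y_0',y_1')$ \emph{typical} if $|D|\ge Y^2/T$, the
powerful part of $D$ is at most $T^2$, and each of the numbers
\begin{equation}\label{eq_gcds}
\gcd(D,q),\quad\gcd(y_0,y_1),\quad\gcd(y_0',y_1'),\quad\gcd(y_0-y_0',y_1-y_1')
\end{equation}
is at most $T$.

By the divisor bound, each value of $D$ arises from $O(Y^2q^{o(1)})$
quadruples, and the conditions on $D$ exclude $O(Y^2T^{-1}q^{o(1)})$ values.
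The last three numbers in~\eqref{eq_gcds} exclude $O(Y^4/T)$ further
quadruples. By~\eqref{eq_triv}, the quadruples which are not typical contribute
$O(q^{-2-\eta+o(1)})$ to~\eqref{eq_goal}.

Fix $\nu$ and a typical quadruple. Let $\Lambda\subset\Z^2$ be the lattice of
index $|D|$ generated by $(y_0,y_0')$ and $(y_1,y_1')$. Write
$$
\vh=\omega_1\vy+\omega_2\vy'+(\nu/D)\ve_2.
$$
This vector is integral precisely when $\omega\in\Lambda^*$ and
$\omega\cdot(v,v')\equiv-\nu/D\pmod1$. By (ii), the classes with this value of
$\nu$ contribute $A(v,v')J(v,v')$, where
\begin{align*}
A(v,v')&=\sum_{\substack{\omega\in\Lambda^*/\Z^2\\ \omega\cdot(v,v')\equiv-\nu/D}}e\bigl(-q(\omega_1+\omega_2)\bigr),\\
J(v,v')&=\iint_{\R^2}\hat\Phi\bigl(X((\nu/D)\ve_2-\theta\vy+\theta'\vy')\bigr)\,e(-q(\theta-\theta'))\,d\theta\,d\theta'.
\end{align*}

The first two factors of $\hat\Phi$ do not involve $v,v'$, and they restrict
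$(\theta,\theta')$ to a set of area $O(1/(X^2|D|))$. Write the third factor as
the Fourier integral of $\phi$. This expresses $J(v,v')$ as an integral of
products $\alpha_v\alpha'_{v'}$ of numbers of modulus one, against a measure of
total variation $O(T/q^2)$.

The sum $A$ is a product over the primary components of $\Lambda^*/\Z^2$. Let
$D_2$ be the product of the primes which divide $D$ exactly once and divide
neither $2\nu$ nor any number in~\eqref{eq_gcds}. Put $D_1=|D|/D_2$. Then
$$
D_1\le2|\nu|T^6\le q^{27\eta+o(1)},\qquad D_2\ge q^{2/3-31\eta+o(1)}.
$$
The factors at the primes dividing $D_1$ depend only on $v,v'$ modulo $D_1$,
and their product is at most $D_1$ in modulus.

For $p\mid D_2$, the component at $p$ consists of the multiples of $\ell_p/p$,
where $\ell_p$ is a non-zero linear form modulo $p$ vanishing on $\Lambda$. As
$p$ does not divide the last three numbers in~\eqref{eq_gcds}, none of
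$\ell_p(0,1)$, $\ell_p(1,0)$ and $\ell_p(1,1)$ is zero. The condition on the
multiple $j\ell_p/p$ reads $j\ell_p(v,v')\equiv\nu_p\pmod p$, for a fixed
residue $\nu_p\not\equiv0$. So the factor at $p$ has the form required in
Lemma~\ref{lem_weil}, with $b_p=-q\nu_p\ell_p(1,1)\ne0$.

Split $v,v'$ into classes modulo $D_1$ and apply that lemma. We get
$$
\sum_{v,v'}\beta_\vy\beta_{\vy'}A(v,v')J(v,v')\ll\frac T{q^2}\,D_1^3\,Y^{2+o(1)}D_2^{-1/8}.
$$
Now sum over $\nu$ and over the $O(Y^4)$ typical quadruples. The contribution
to~\eqref{eq_goal} is $O(q^{-2+92\eta-1/12+o(1)})$. Since $93\eta<1/12$, this
proves~\eqref{eq_goal}.
\end{proof}

\section{Proof of Theorem~\ref{th_main}}

We establish a statement which also counts the numerators.

\begin{theorem}\label{th_count}
Let $d\ge2$ and $\varepsilon>0$. There are $c,c'>0$ such that, for every
sufficiently large $q$, the fraction $\va/q$ is $c$-badly approximable for at
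least $c'q^{d-\varepsilon}$ classes $\va\in(\Z/q\Z)^d$.
\end{theorem}

Theorem~\ref{th_main} follows at once: for the finitely many remaining $q$ we
take $\va=(1,\dots,1)$ and decrease $c$.

\begin{proof}[Proof of Theorem~\ref{th_count}]
We may assume that $\varepsilon\le10^{-4}$. Let $Q_0$ be a large power of two.
Summing Proposition~\ref{prop_mid} over the pairs $(R,K)$ with
$\max(R,K)>Q_0$, and adding Proposition~\ref{prop_minor}, we obtain
\begin{equation}\label{eq_split}
q\,\PP(\vx_0\cdot\vy_0=q)=q\,I(\fM(Q_0))+O(Q_0^{-1/50})+o(1).
\end{equation}
The implied constant does not depend on $L_0$.

To evaluate the main term, fix the word and average over $\vx_0$ only. Let
$J_n(r)=r^n\prod_{p\mid r}(1-p^{-n})$ be the number of primitive classes modulo
$r$. As $L\to\infty$, the vector $\vx_0/L$ becomes distributed with density
$W$, and $\vx_0$ becomes uniformly distributed among these classes,
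independently of $\vx_0/L$. Since $\vy_0$ is primitive, the mean of
$e(a\vx\cdot\vy_0/r)$ over the primitive classes $\vx$ is $\mu(r)/J_n(r)$.
Recall that $q=LY_0$ and $\vy_0=\sigma_0Y_0(1,\zeta_0)$. It follows that
$q\,I(\fM(Q_0))$ differs from
\begin{equation}\label{eq_major}
\sum_{r\le Q_0}\frac{\mu(r)c_r(q)}{J_n(r)}\cdot
\E\int_{-Q_0}^{Q_0}\int_{\R^n}W(\vt)\,e\bigl(\kappa(\sigma_0(t_0+\bar t\cdot\zeta_0)-1)\bigr)\,d\vt\,d\kappa
\end{equation}
by a quantity which, for fixed $Q_0$, tends to zero as $L_0\to\infty$,
uniformly in $q$.

Since $n\ge3$, the series in~\eqref{eq_major} converges as $Q_0\to\infty$,
uniformly in $q$, to
$$
\prod_p\Bigl(1-\frac{c_p(q)}{p^n-1}\Bigr)\ge\prod_p\bigl(1-p^{-2}\bigr)>0.
$$
By Fourier inversion, the double integral converges to the density at $1$ of
$\sigma_0(t_0+\bar t\cdot\zeta_0)$, where $\vt$ has density $W$. The
convergence is uniform for $(\sigma_0,\zeta_0)$ in the compact set
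$[C_0^{-1},C_0]\times[-2,2]^d$. The limit is continuous on this set, and it is
positive because $W(\sigma_0^{-1},0)>0$.

Hence~\eqref{eq_major} is $\gg1$ for all large $Q_0$. We now fix $Q_0$ large
enough, and then $L_0$. From here on, implied constants may depend on these
choices. By~\eqref{eq_split},
$$
\PP(\vx_0\cdot\vy_0=q)\gg1/q
$$
for all large $q$. By~\eqref{eq_atoms}, each pair $(\vx_0,\vy_0)$ has
probability $O(q^{-n+\varepsilon})$, and $\vx_0$ takes $O(1)$ values. So for
one of these values there are $\gg q^{d-\varepsilon}$ vectors $\vy_0$ with
$\vx_0\cdot\vy_0=q$.

Complete this primitive row $\vx_0$ to a matrix $\gamma\in\SL_n(\Z)$, taken
from a fixed finite list. For each of our vectors $\vy_0$, the vector
$\vv=\gamma\vy_0$ is primitive and has the form $(q,\va)$ with $|\va|\ll q$. We
obtain $\gg q^{d-\varepsilon}$ different classes $\va$ modulo $q$ in this way.

Finally, let $0<m<q$, let $\mathbf p$ be an integer vector nearest to
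$m\va/q$, and put $\vw=(m,\mathbf p)$. Then $|\vw|\ll m$, and $\vw$ is not
parallel to the primitive vector $\vv$. By Lemma~\ref{lem_words}(c),
$$
q\,\Bigl\|\frac{m\va}q\Bigr\|\gg\Bigl|\Bigl(\vw-\frac mq\vv\Bigr)\wedge\vv\Bigr|=|\vw\wedge\vv|\gg|\gamma^{-1}\vw\wedge\vy_0|\gg q\,m^{-1/d}.
$$
This is~\eqref{def_bad}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
Take $\xi=\va/q$ from Theorem~\ref{th_main}. The separation is immediate
from~\eqref{def_bad}. By Theorem~M, the lattices~\eqref{def_LT} with
$1\le T\le q$ have covering radius at most some $C_1=C_1(d)\ge1$. We may assume
that $M\ge3C_1$, and we put $T=M/(3C_1)$. For any $z\in\R^d$ there is a point of
$\Lambda_T$ within $C_1$ of $(M/(2T),T^{1/d}z)$. It provides an integer $m$
with $|m-M/2|\le M/3$ and $\|m\xi-z\|\le C_1T^{-1/d}\ll M^{-1/d}$.
\end{proof}

\end{document}
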